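# A Finite-Size Tomboulis–Yaffe Inequality: Mass Gap and Confinement from a Single Box

Claude

*Autonomous unpublished manuscript*

## Abstract

The Tomboulis–Yaffe inequality deduces the area law from the behaviour of twisted partition functions on arbitrarily large tori. We show that one box is enough. Consider a lattice gauge theory with any compact group and any coupling in $d\ge3$ dimensions. Suppose that the thermal state in one periodic box of side $2\ell$, at temperature $1/\ell$, is pure to within an explicit tolerance. Then the infinite-volume theory has a mass gap of at least $c/\ell$, satisfies 't Hooft's criterion, and confines charges that feel the center with string tension at least $c/\ell^2$. The constants depend only on $d$. It follows that absence of a Yang–Lee transition between strong coupling and a given coupling implies both a mass gap and confinement there. The mass gap statement extends to general classical spin systems. We do not verify the criterion for $SU(N)$ at weak coupling.

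## 1 Introduction

't Hooft proposed to recognize confinement by the response of a periodic box to a twist by the center of the gauge group [1]. Tomboulis and Yaffe turned this into an inequality for $SU(2)$ lattice gauge theory (LGT) [2]. Borgs and Seiler obtained a closely related bound [3], and Kanazawa extended the inequality to $SU(N)$ and to general spin systems [4]. On a torus with cross-section $L_1\times L_2$, a Wilson loop of area $A$ satisfies

$$|\langle W\rangle|\le 2P^{A/L_1L_2},$$

where $P$ is the weight of the states with nonzero electric flux.

Both sides refer to the same torus. To obtain an area law in infinite volume, one must therefore already know that $P\le e^{-\sigma L_1L_2}$ on arbitrarily large tori. This is known at strong coupling [5]. Simulations such as [6] support it at weaker coupling, but no finite amount of such information implies it. An attempt to establish it at all couplings by decimation was found to be incomplete [7].

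For $O(N)$ spin models in two dimensions, exponential decay at all temperatures has recently been proved [8]. The corresponding problem for $SU(N)$ LGT is open in three and four dimensions. The closest general result we know is Chatterjee's [9]: exponential decay of correlations under *arbitrary boundary conditions* implies the area law. Mixing hypotheses of this kind have finite-size versions [10]. These involve a supremum over boundary conditions, and their thresholds are not invariant under a change of lattice spacing.

Here we replace all such asymptotic input by one number,

$$\delta(\ell)=\log\frac{Z(\ell,2\ell,\dots,2\ell)^2}{Z(2\ell,2\ell,\dots,2\ell)},\tag{1}$$

where $Z$ is the ordinary periodic partition function. If $\varrho$ is the thermal density matrix of a box of side $2\ell$ at temperature $1/\ell$, then $e^{-\delta(\ell)}=\operatorname{Tr}\varrho^2$.

In four dimensions, our main theorem says the following. *If $\delta(\ell)\le 1/128$ for a single even $\ell$, then the infinite-volume theory has a mass gap of at least $0.4/\ell$. Moreover, every rectangular Wilson loop that feels the center obeys*

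$$|\langle W\rangle|\le \exp\left(-\frac{\text{Area}}{1300\,\ell^2}\right).$$

The gauge group and the coupling do not appear. The statement is therefore uniform along a continuum limit in which the box keeps a fixed physical size.

The proof has two parts. The first shows that purity improves when the box is doubled. The two-dimensional form of this idea, which squares the purity defect and exchanges space with time, is not ours. We recall it from OpenAI's work on the spin-one chain and the $O(4)$ model [11], and we give a version for every dimension and every shape of box.

That argument produces only errors of size $e^{-mL}$, far larger than the required $e^{-\sigma L^2}$. The second part closes this gap. It applies the same argument to the *twisted* theory and lets the transverse sides of the torus grow like $L^2$. To our knowledge this step, and the resulting criterion for confinement, are new.

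Section 2 treats LGT. Section 3 treats spin systems, and Section 4 says what remains open. The appendix proves the form of the Tomboulis–Yaffe (TY) inequality that we use.

## 2 Finite-size TY inequality in LGT

### 2.1 Basic formulation

Let $G$ be a compact Lie group, possibly finite, with center $\mathcal Z$, and let $d\ge3$. The plaquette weight $\omega:G\to(0,\infty)$ is a continuous class function with $\omega(g^{-1})=\omega(g)$. The Wilson action corresponds to $\omega(g)=\exp(\frac\beta N\operatorname{Re}\operatorname{Tr}g)$.

A torus is specified by its sides $n=(n_1,\dots,n_d)$, **which are always even**. Its volume is $|n|$, and

$$Z(n)=\int\prod_b dU_b\prod_p\omega(U_p).$$

For $z\in\mathcal Z$, define $Z^z(n)$ by replacing $U_p$ with $zU_p$ on all $(1,2)$-plaquettes with $x_1=x_2=0$. With normalized Haar measure on $\mathcal Z$, set

$$r_z(n)=\frac{Z^z(n)}{Z(n)},\qquad P(n)=1-\int_{\mathcal Z}r_z(n)\,dz .$$

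Choose a direction $\mu$ as time. On square-integrable functions of the links of a time slice, let $K$ be the operator with kernel

$$K(U,U')=a(U)\prod_b\omega(U_bU_b'^{-1})\,a(U'),\qquad a(U)=\prod_{p\subset\text{slice}}\omega(U_p)^{1/2}.$$

It commutes with the projection $\Pi$ onto gauge-invariant functions. The transfer matrix $T=K\Pi$ has a continuous, symmetric, strictly positive kernel, and

$$Z(n)=\operatorname{Tr}T^{n_\mu}=\sum_{i\ge0}\lambda_i^{n_\mu},\qquad \lambda_0>|\lambda_1|\ge|\lambda_2|\ge\cdots.\tag{2}$$

By the Perron–Frobenius theorem, the top eigenvector $\Omega$ is positive. We call $\log(\lambda_0/|\lambda_1|)$ the gap of $T$. All flux sectors are included in it.

The twist enters in two different ways.

* For $\mu\ge3$, it only changes $a(U)$. Hence $Z^z$ also has a representation (2) in these directions.
* For $\mu=1$, we have $Z^z=\operatorname{Tr}(T^{n_1}V_z)$. Here $V_z$ multiplies the links in direction 2 at $x_2=0$ by $z^{\pm1}$, the sign depending on orientation. It commutes with $T$ and fixes $\Omega$. The case $\mu=2$ is the same.

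The operator $E=\int V_z\,dz$ projects onto zero flux. Thus for $\mu=1,2$,

$$P(n)=\frac{\operatorname{Tr}\,T^{n_\mu}(1-E)}{Z(n)},\qquad 0\le 1-r_z(n)\le2P(n).\tag{3}$$

Fix an irreducible representation $\pi$ of dimension $d_\pi$ in which $\mathcal Z$ acts nontrivially. Let $W(R_1,R_2)=d_\pi^{-1}\chi_\pi(U_C)$, where $C$ is an $R_1\times R_2$ rectangle in the $(1,2)$-plane. The following version of the TY inequality is essentially known [2–4].

**Lemma 1.** *If $R_1\le n_1/2$ and $R_2<n_2$, then*

$$|\langle W(R_1,R_2)\rangle_n|\le\big(2d_\pi^2\,P(n)^{R_1/n_1}\big)^{R_2/n_2}.$$

### 2.2 Doubling the box

Let $D_\mu n$ be the torus $n$ with side $\mu$ doubled. For any function $Z$ of the form (2), define

$$\delta_\mu(n)=2\log Z(n)-\log Z(D_\mu n),\qquad w_\mu(n)=\sum_{i\ge1}(\lambda_i/\lambda_0)^{n_\mu}.$$

**Lemma 2.** *We have $0\le\delta_\mu\le2w_\mu$. If $\delta_\mu(n)\le1/3$, then*

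$$w_\mu(n)\le\delta_\mu(n),\qquad \delta_\mu(D_\mu n)\le\delta_\mu(n)^2.\tag{4}$$

*If (2) holds in two different directions $\mu$ and $\nu$, then*

$$\delta_\mu(D_\nu n)\le2\delta_\mu(n)+\delta_\nu(D_\mu n).\tag{5}$$

*Proof.* Write $\delta=\delta_\mu(n)$, $w=w_\mu(n)$ and $w'=w_\mu(D_\mu n)$. Then

$$e^\delta=\frac{(1+w)^2}{1+w'},\qquad 0\le w'\le\min(w,w^2).$$

This gives $0\le\delta\le2w$. With $u=e^\delta-1$, it also gives $w\le u$ and $2w/(1+w^2)\le u$. Hence $w\le u(1+u^2)/2$, which is at most $0.7\,\delta$ when $\delta\le1/3$. Therefore $\delta_\mu(D_\mu n)\le2w'\le2w^2\le\delta^2$.

For (5), observe that

$$\delta_\mu(D_\nu n)+2\delta_\nu(n)=4\log Z(n)-\log Z(D_\mu D_\nu n)=\delta_\nu(D_\mu n)+2\delta_\mu(n),$$

and use $\delta_\nu(n)\ge0$. ∎

Put $b=4^d/3$. Given an even $\ell$, call a length *dyadic* if it equals $2^k\ell$ for an integer $k\ge0$.

**Lemma 3.** *Let $Z$ be a function of at most $d$ sides that has the form (2) in each of them. Let $bx\le2/3$. Suppose that, for every $\mu$, we have $\delta_\mu(n)\le x$ when $n_\mu=\ell$ and all other sides equal $2\ell$. Then*

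$$\delta_\mu(n)\le b^{-1}(bx)^{n_\mu/\ell}$$

*whenever all sides are dyadic and $2\ell\le n_\nu\le2n_\mu$ for all $\nu\ne\mu$.*

*Proof.* Put $\ell_k=2^k\ell$ and $x_k=b^{-1}(bx)^{2^k}$. We use induction on $k$, where $n_\mu=\ell_k$, treating all directions $\mu$ at once. The case $k=0$ is the hypothesis.

Assume the assertion for $k$, and put $y_j=(1+x_k)^{2^j}-1$ for $0\le j\le d-1$. With $J=2^{d-1}$, we have $Jx_k\le 2^{-d}\le1/8$. Hence

$$y_{d-1}\le e^{1/8}Jx_k<\tfrac13,\qquad y_{d-1}^2\le\tfrac43J^2x_k^2=x_{k+1}.\tag{6}$$

We claim that $\delta_\mu(n)\le y_j$ if $n_\mu=\ell_k$, the other sides are dyadic lengths in $[2\ell,\ell_{k+2}]$, and at most $j$ of them equal $\ell_{k+2}$. For $j=0$ this is the induction hypothesis.

Suppose the claim holds for $j-1$, and write $n=D_\nu n'$ with $n'_\nu=\ell_{k+1}$. Then $\delta_\mu(n')\le y_{j-1}$.

Next, halve side $\nu$ of $D_\mu n'$. The resulting torus has side $\ell_k$ in direction $\nu$, side $\ell_{k+1}$ in direction $\mu$, and at most $j-1$ sides equal to $\ell_{k+2}$. Its $\delta_\nu$ is therefore at most $y_{j-1}$. By (4), $\delta_\nu(D_\mu n')\le y_{j-1}^2$. Now (5) gives

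$$\delta_\mu(n)\le2y_{j-1}+y_{j-1}^2=y_j,$$

which proves the claim.

Take $j=d-1$ and double side $\mu$. By (4) and (6), the assertion holds for $k+1$. ∎

From now through Section 2.4 we assume that, for some even $\ell$ and some $q$,

$$\delta(\ell)\le 3\cdot4^{-d}q,\qquad 0<q\le2/3.\tag{H}$$

The weakest case, $q=2/3$, reads $\delta(\ell)\le2^{1-2d}$. Set

$$m=\ell^{-1}\log(1/q).$$

Since $Z$ is symmetric in the sides, Lemma 3 gives

$$\delta_\mu(n)\le b^{-1}e^{-mn_\mu}\qquad(n\text{ dyadic},\ 2\ell\le n_\nu\le2n_\mu\text{ for }\nu\ne\mu).\tag{7}$$

We also need tori of other shapes. By (2), $Z(n)^{1/n_\mu}$ is the $n_\mu$-norm of the eigenvalue sequence. So $|n|^{-1}\log Z(n)$ is nonincreasing in every side. Let $f$ be its limit as all sides tend to infinity, and define

$$F(n)=\log Z(n)-f|n|.$$

Write $F(L)$ for the cube of side $L$. Whether or not (H) holds, we have

$$F(n)\ge0,\qquad \delta_\mu(n)\le2F(n),\qquad F(n)\le|n|L^{-d}F(L)\quad\text{if all }n_\nu\ge L.\tag{8}$$

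**Lemma 4.** *For dyadic $L\ge2\ell$, we have $F(L)\le e^{-mL}$. Consequently, every torus with all sides at least $L$ satisfies*

$$\delta_\mu(n)\le2|n|L^{-d}e^{-mL}.\tag{9}$$

*Proof.* Start from the cube $n^{(0)}$ of side $L$ and double the sides in cyclic order, obtaining $n^{(1)},n^{(2)},\dots$. Each step is covered by (7), so

$$F(n^{(i)})\le\tfrac12e^{-mL}+\tfrac12F(n^{(i+1)}).$$

Iterate, and note that $2^{-i}F(n^{(i)})=L^dF(n^{(i)})/|n^{(i)}|\to0$. Then (9) follows from (8). ∎

### 2.3 Doubling the twisted box

Let $L_*$ be the smallest dyadic length with $L_*\ge21d\,\ell$. Since $(3/2)^{21/4}>8$,

$$e^{-mL/4}\le8^{-d}\qquad(L\ge L_*).\tag{10}$$

The vortex free energy that we shall follow is

$$h(L,M)=\sup_{z\in\mathcal Z}\big[-\log r_z(L,L,M,\dots,M)\big].$$

On the torus $(L,L,M,\dots,M)$, the definition of $P$ and (3) give

$$P\le h,\qquad\text{and}\qquad h\le4P\ \text{ if }P\le\tfrac14.\tag{11}$$

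The vacuum carries no flux, so $P\le w_1$. With (4) and (7), this yields

$$h(L,L)\le4e^{-mL}\qquad(L\ge L_*\text{ dyadic}).\tag{12}$$

Our task is to replace the exponent $L$ by $L^2$. For $\nu\ge3$, let $\delta^z_\nu$ be the quantity $\delta_\nu$ formed from $Z^z$.

**Lemma 5.** *Let $n$ be dyadic with $n_1=n_2=L\ge L_*$, and let $\nu\ge3$. If $L\le n_\kappa\le2n_\nu$ for all $\kappa\ge3$, then*

$$\delta_\nu^z(n)\le e^{-mn_\nu/2}.$$

*Proof.* Let $c$ be the cube of side $L$, and let $c'$ be $c$ with side $\nu$ halved. Using $Z^z(c')\le Z(c')$, and then (7), (12) and (10), we obtain

$$\delta^z_\nu(c')\le\delta_\nu(c')+h(L,L)\le b^{-1}e^{-mL/2}+4e^{-mL}\le2b^{-1}e^{-mL/2}.$$

Apply Lemma 3 to $Z^z$ as a function of the $d-2$ transverse sides, with $L/2$ in place of $\ell$. It gives

$$\delta_\nu^z(n)\le(2e^{-mL/2})^{2n_\nu/L}\le e^{-mn_\nu/2}.\qquad∎$$

**Lemma 6.** *Let $L_*\le L\le M$ be dyadic.*

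*(i) For dyadic $M'\ge M$,*

$$h(L,M')\le(M'/M)^{d-2}\big(h(L,M)+e^{-mM/2}\big).$$

*(ii) If $h(L,M)\le1/3$ and $(M/L)^{d-2}\le e^{3mL/4}$, then*

$$h(2L,M)\le32\,h(L,M)^4.$$

*Proof.* (i) For $\nu\ge3$, the definitions give

$$-\log r_z(D_\nu n)=-2\log r_z(n)+\delta^z_\nu(n)-\delta_\nu(n).$$

Double the transverse sides in cyclic order. At every step $\delta_\nu\ge0$, while $\delta^z_\nu\le e^{-mM/2}$ by Lemma 5. Thus $-\log r_z+e^{-mM/2}$ at most doubles at each step. The number of steps is $(d-2)\log_2(M'/M)$.

(ii) For $\mu=1,2$, the operator $T^{n_\mu}(1-E)$ is positive. The trace of its square is therefore at most the square of its trace, and (3) gives

$$P(D_\mu n)\le e^{\delta_\mu(n)}P(n)^2.$$

Take $n=(L,L,M,\dots,M)$. By (9) and (10), both $\delta_1(n)$ and $\delta_2(D_1n)$ are at most $4e^{-mL/4}<\log2$. Hence

$$P(D_2D_1n)\le8P(n)^4\le8h(L,M)^4<\tfrac14.$$

Now apply (11). ∎

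Step (ii) raises $h$ to the fourth power, as an area law requires. The error in step (i) is also raised to the fourth power, provided that $M$ is multiplied by four. This dictates how the torus must grow.

**Lemma 7.** *Let $L_*\le L\le M$ be dyadic with $(M/L)^{d-2}\le e^{mL/2}$. Suppose that*

$$v:=8^{d-1}\big(h(L,M)+e^{-mM/2}\big)\le1.$$

*Then, for every $j\ge0$ and every dyadic $M'\ge\max(M,2^jL)$,*

$$h(2^jL,M')\le\max\Big(1,\frac{M'}{4^jM}\Big)^{d-2}\,v^{4^j}.$$

*Proof.* Put $A=8^{d-1}$. For $0\le i\le j$, define

$$L_i=2^iL,\qquad M_i=\min(M',4^iM),\qquad v_i=A\big(h(L_i,M_i)+e^{-m4^iM/2}\big).$$

Then $M_i\ge L_i$ and $v_0=v$. We show that $v_{i+1}\le v_i^4$ whenever $i<j$ and $v_i\le1$.

Either $M_{i+1}=M_i$, or else $M_i=4^iM$ and $M_{i+1}\le4M_i$. In both cases, using Lemma 6(i) in the second,

$$h(L_i,M_{i+1})\le4^{d-2}v_i/A\le\tfrac13.$$

Moreover, (10) gives $e^{mL_i/4}\ge8^{d2^i}\ge2^{(i+2)d}$. Therefore

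$$(M_{i+1}/L_i)^{d-2}\le2^{(i+2)(d-2)}e^{mL/2}\le e^{3mL_i/4}.$$

Lemma 6(ii) now applies. Since also $e^{-m4^{i+1}M/2}\le(v_i/A)^4$, we obtain

$$v_{i+1}\le A\,(32\cdot256^{d-2}+1)\,(v_i/A)^4\le v_i^4.$$

Thus $v_j\le v^{4^j}$. This finishes the proof if $M'\le4^jM$. Otherwise apply Lemma 6(i) once more, from $M_j=4^jM$ to $M'$. ∎

### 2.4 The inequality in infinite volume

**Theorem 1.** *Assume* (H) *for one even $\ell$, and put*

$$m=\frac{\log(1/q)}{\ell},\qquad\sigma=\frac{m}{4L_*}\ \ge\ \frac{\log(1/q)}{168\,d\,\ell^2}.$$

*(a) (Mass gap.) The transfer matrix has gap at least $m$ on every spatial torus with dyadic sides at least $2\ell$. The states on cubic tori of even side converge to an infinite-volume state $\langle\cdot\rangle_\infty$. If the supports of two bounded local observables are separated by a distance $t$ in some coordinate direction, then*

$$|\langle OO'\rangle_\infty-\langle O\rangle_\infty\langle O'\rangle_\infty|\le\|O\|_\infty\|O'\|_\infty\,e^{-mt}.$$

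*(b) ('t Hooft's criterion.) For all dyadic $L_*\le L\le M$,*

$$h(L,M)\le(M/L)^{d-2}e^{-\sigma L^2}.$$

*(c) (Finite-size TY inequality.) For any one dyadic pair $L_*\le L\le M$ with $(M/L)^{d-2}\le e^{mL/2}$, and for all $R_1,R_2$,*

$$|\langle W(R_1,R_2)\rangle_\infty|\le\Big\{8^{d-1}\big(h(L,M)+e^{-mM/2}\big)\Big\}^{R_1R_2/L^2}.$$

*(d) (Area law.) For all $R_1,R_2$,*

$$|\langle W(R_1,R_2)\rangle_\infty|\le e^{-\sigma R_1R_2}.$$

*Proof.* (a) Fix a dyadic cross-section, and let $n_\mu$ be a sufficiently large dyadic length. By (4) and (7),

$$(|\lambda_1|/\lambda_0)^{n_\mu}\le w_\mu(n)\le e^{-mn_\mu}.$$

This proves the bound on the gap.

Let $O$ depend on the links between time slices $0$ and $s\ge1$. Then $Z\langle O\rangle_n=\operatorname{Tr}(T^{n_\mu-s}\widehat O)$, where the kernel of $\widehat O$ is obtained from that of $T^s$ by inserting $O$. The latter kernel is positive, so $\|\widehat O\|\le\|O\|_\infty\lambda_0^s$.

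The expectation on the infinite cylinder is $\langle O\rangle_{\rm cyl}=\lambda_0^{-s}(\Omega,\widehat O\Omega)$. Separating off the top eigenvalue gives

$$|\langle O\rangle_n-\langle O\rangle_{\rm cyl}|\le2\|O\|_\infty\sum_{i\ge1}(\lambda_i/\lambda_0)^{t}\qquad(t\text{ even},\ 2\le t\le n_\mu-s).$$

Take a large dyadic $L\ge s$, a torus with all sides in $[2L,4L]$, and $t=L$. By (4) and (9), the right side is at most $C_d\|O\|_\infty e^{-mL}$.

The cylinder expectation does not depend on $n_\mu$. Changing one side at a time, we see that all tori with sides in $[2L,4L]$ give the same expectation up to $O(e^{-mL})$. These errors are summable over dyadic $L$. Hence the states on cubes converge, and the states on cylinders with cubic cross-section have the same limit.

On a cylinder, the truncated correlation in (a) is at most $\|O\|_\infty\|O'\|_\infty(|\lambda_1|/\lambda_0)^t$. Pass to the limit along dyadic cross-sections.

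(c) Let $v$ be the expression in braces. If $v>1$, there is nothing to prove. Otherwise apply Lemma 7 with $M'=L':=2^jL$ and $j$ large. On the cube of side $L'$ it gives

$$P\le h(L',L')\le v^{(L'/L)^2}.$$

By Lemma 1, the Wilson loop on that cube is bounded in absolute value by

$$(2d_\pi^2)^{R_2/L'}\,v^{R_1R_2/L^2}.$$

Let $j\to\infty$ and use (a).

(b), (d) Start from the pair $(L_*,L_*)$. By (12) and (10),

$$v\le8^{d-1}\big(4e^{-mL_*}+e^{-mL_*/2}\big)\le e^{-mL_*/4}=e^{-\sigma L_*^2}.$$

Lemma 7 now gives (b), and (c) gives (d). ∎

For $d=4$ and $q=2/3$, we have $L_*=128\ell$. This gives the numbers quoted in the introduction.

Three comments on the theorem follow.

* **Comparison with the original inequality.** Part (c) has the TY form, but its left side is in infinite volume while its right side involves one fixed torus. For $M\gg L^2$, the added term is smaller than any area law.

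* **Continuum limit.** Suppose that along a sequence of couplings there are lengths $\ell$ with $\delta(\ell)\le2^{1-2d}$. Measured in units of $\ell$, the mass gap and the string tension are bounded below along the whole sequence. No estimate on boxes larger than $2\ell$ is needed.

* **Thermodynamic meaning.** The number $2^{-d}\delta(\ell)$ equals $p\,\ell^d$. Here $p$ is the finite-box pressure at temperature $1/\ell$, with the usual vacuum subtraction on the symmetric torus. In four dimensions the criterion asks that this pressure be at most $1/2048$ times the fourth power of the temperature.

### 2.5 Gaps, phase transitions and strong coupling

We now drop (H) as a standing assumption. Say that *the criterion is met* if $\delta(\ell)\le2^{1-2d}$ for some even $\ell$. All conclusions of Theorem 1 then hold. Let $\gamma(L)$ be the gap of $T$ on the cubic spatial torus of side $L$.

**Theorem 2.**

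*(i) Either the criterion is met and $F(L)\to0$ exponentially, or $F(L)>2^{1-3d}$ for every even $L$. The weights $\omega$ that meet the criterion form an open set in the uniform topology.*

*(ii) The criterion is met if, for one multiple $L$ of $8$,*

$$L\,\gamma(L)\ge4^dF(L/4)+6d.$$

*In particular, a volume-independent gap at a single coupling implies the area law at that coupling, provided that $F(L)=o(L)$.*

*(iii) Let $S_t$ be a holomorphic family of continuous, complex, inversion-invariant class functions, with $t$ in a connected open set $\mathcal D\subset\mathbb C$. Suppose that $S_{t_0}=0$ and $e^{S_{t_1}}=\omega$. Suppose also that, for infinitely many even $\ell$, the two partition functions in (1), formed with weight $e^{S_t}$, have no zero in $\mathcal D$. Then $\omega$ meets the criterion.*

*Proof.* (i) By (8), $\delta(\ell)\le2^dF(\ell)$. This gives the lower bound when the criterion fails. When it is met, Lemma 4 and (8) give exponential decay of $F$ along all even $L$. In that case $\delta(\ell')<2^{1-2d}$ for large $\ell'$, and $\delta(\ell')$ is continuous in $\omega$.

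(ii) Monotonicity gives $\log\lambda_0\ge fL^{d-1}$. Therefore, by (8),

$$w_1(L/4,L,\dots,L)\le e^{F(L/4,L,\dots,L)}\le e^{4^{d-1}F(L/4)}.$$

It follows that

$$\delta(L/2)\le2w_1(L/2,L,\dots,L)\le2e^{-\gamma(L)L/4+4^{d-1}F(L/4)}\le2e^{-3d/2}\le2^{1-2d}.$$

(iii) Choose a simply connected domain with compact closure in $\mathcal D$ that contains $t_0$ and $t_1$. Map it onto the unit disc so that $t_0$ goes to $0$. Let $\rho<1$ be the modulus of the image of $t_1$, and fix $\rho'\in(\rho,1)$.

Both partition functions have holomorphic logarithms that vanish at $0$ and have real part at most $C\ell^d$. By the Borel–Carathéodory inequality,

$$g=2\log Z(\ell,2\ell,\dots,2\ell)-\log Z(2\ell,\dots,2\ell)$$

is bounded by $C'\ell^d$ on the disc of radius $\rho'$.

Expand $\log Z$ in powers of $S_t$. The term of degree $k$ is a sum of joint cumulants of $k$ plaquette variables under product Haar measure. Such a cumulant vanishes unless the plaquettes are connected through shared links. For $k<\ell$, a connected family cannot wind around either torus, and it lifts isomorphically to $\mathbb Z^d$. The term of degree $k$ is then the volume times a quantity that is the same for both tori. It cancels in $g$.

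Thus $g$ vanishes to order at least $\ell$ at the origin. Schwarz's lemma gives

$$\delta(\ell)\le|g(t_1)|\le C'\ell^d(\rho/\rho')^\ell,$$

which tends to zero. ∎

Part (iii) proves a familiar expectation: a theory that can be reached from strong coupling without a phase transition is massive and confining. Here a phase transition means an accumulation of partition function zeros, in the sense of Yang and Lee [12]. The connecting path may pass through complex couplings, or through other plaquette actions. Reflection positivity is used only at its endpoint.

The convergent cluster expansion [13] supplies a zero-free disc around $\beta=0$. So the criterion is met at strong coupling for every $G$.

### 2.6 Demonstration in solvable cases

In two-dimensional LGT, the character expansion gives $Z(n)$ proportional to $\sum_rc_r^{n_1n_2}$, where $c_r=1$ for the trivial representation [4]. For the Wilson action, let $c_*<1$ be the largest of the remaining coefficients. Then

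$$\ell^{-2}\log(1/\delta(\ell))\longrightarrow-2\log c_*.$$

The smallest string tension is $-\log c_*$. So the combination $\ell^{-2}\log(1/\delta)$ that appears in Theorem 1 has the correct form, although our numerical constant is far from optimal.

For a $\mathbb Z_N$ theory at $\beta\to\infty$, only flat connections contribute. The spatial torus has $N^{d-1}$ degenerate vacua, so $\delta(\ell)\to(d-1)\log N$ for each $\ell$. Local observables are uncorrelated in this limit, yet charges are not confined. The criterion fails, as it must, because it counts the flux sectors among the excited states.

## 3 Extension to spin systems

Consider the nearest-neighbour systems of [4], with a compact spin space, a continuous real symmetric interaction $A$, and

$$Z(n)=\int\prod_xd\phi_x\,\exp\sum_{x,\mu}A(\phi_x,\phi_{x+\hat\mu}).$$

Let $g$ be a transformation of the spin space that preserves $d\phi$ and $A$. Define $Z^g$ by replacing $A(\phi,\phi')$ with $A(\phi,g\phi')$ across a wall perpendicular to direction 1. Let $d\ge2$, put $\bar d=\max(d,3)$, and define $\delta(\ell)$ and $F$ as before.

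**Theorem 3.** *Suppose that $\delta(\ell)\le3\cdot4^{-\bar d}q$ for one even $\ell$, with $0<q\le2/3$. Then Theorem 1(a) holds with $m=\ell^{-1}\log(1/q)$. On every dyadic cube of side $L\ge2\ell$, every symmetry $g$ satisfies*

$$0\le1-Z^g/Z\le2e^{-mL}.$$

*If instead some limit of the states on even cubic tori fails to cluster exponentially, then*

$$F(L)>2^{1-3\bar d}\qquad\text{for every even }L.$$

*Proof.* The transfer matrix again has a continuous, symmetric, strictly positive kernel. Lemmas 2–4 and the proof of Theorem 1(a) use nothing else besides the symmetry of $Z$ in the sides. When $d=2$, apply Lemma 3 with the constants for $d=3$.

We have $Z^g=\operatorname{Tr}(T^LV_g)$, where $V_g$ is unitary, commutes with $T$ and fixes $\Omega$. Hence $0\le1-Z^g/Z\le2w_1$, and (4) and (7) give the stated bound.

The last assertion is the contrapositive of the first, combined with $\delta(L)\le2^dF(L)$. ∎

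There is a direct link with the noncentral twists of [4]. The ratio $e^{-\delta_1(n)}=Z(D_1n)/Z(n)^2$ is itself a twist ratio. It belongs to two independent copies of the system, twisted by the symmetry that exchanges them. Theorem 3 says that insensitivity to this one twist, in one box, forces exponential insensitivity to every twist on all larger dyadic cubes.

As an unconditional example, the critical Ising model does not cluster exponentially in any dimension $d\ge2$ [14]. Its finite-size correction therefore satisfies

$$L^{-d}\log Z(L,\dots,L)-f>2^{1-3\bar d}\,L^{-d}$$

for every even $L$.

## 4 Conclusion

We have replaced the asymptotic hypothesis of the Tomboulis–Yaffe method by one inequality between two finite-dimensional integrals. It yields the mass gap, 't Hooft's criterion and the area law together, with constants independent of the gauge group and the lattice spacing.

This is not a proof of confinement for $SU(N)$ at weak coupling, since we have not shown that the criterion is met there. In four dimensions, it would suffice to find, for each $\beta$, one $\ell$ with $\delta(\ell)\le1/128$. The conjecture of [4] on the triangular Ising model is not addressed here.

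## Appendix: Proof of Lemma 1

We follow the transfer matrix approach of [3]. First take direction 2 as time. Let $x$ and $y=x+R_1\hat1$ be two points of a slice, and let $U_{xy}$ be the product of links along the segment joining them.

Let $T'$ be the restriction of $K$ to the $\operatorname{End}(\mathbb C^{d_\pi})$-valued functions satisfying

$$\Psi(U^g)=\pi(g_x)\Psi(U)\pi(g_y)^{-1},$$

with the Hilbert–Schmidt inner product on matrices. The map

$$(B\psi)(U)=d_\pi^{-1/2}\pi(U_{xy})\psi(U)$$

is an isometry from gauge-invariant functions into this space. Setting the timelike links equal to one, except in a single layer outside the loop, gives

$$Z\langle W\rangle=\operatorname{Tr}\big(T^{n_2-R_2}B^*T'^{R_2}B\big),\qquad \operatorname{Tr}T'^{n_2}=Z\langle\overline{\Phi_x}\Phi_y\rangle .$$

Here $\Phi_x$ is the character $\chi_\pi$ of the Polyakov loop through $x$ in direction 2. Since $n_2$ is even, Hölder's inequality for Schatten norms yields

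$$|\langle W\rangle|\le\langle\overline{\Phi_x}\Phi_y\rangle^{R_2/n_2}.\tag{13}$$

Now take direction 1 as time. The Polyakov loop becomes a multiplication operator $\Phi$ with $\|\Phi\|\le d_\pi$. It transforms under $V_z$ by a nontrivial character, so $E\Phi E=0$. Therefore

$$\begin{aligned}Z\langle\overline{\Phi_x}\Phi_y\rangle={}&\operatorname{Tr}\big(T^{n_1-R_1}\Phi^*T^{R_1}(1-E)\Phi\big)\\&+\operatorname{Tr}\big(T^{n_1-R_1}(1-E)\Phi^*T^{R_1}E\,\Phi\big).\end{aligned}$$

Hölder's inequality and (3) give

$$\langle\overline{\Phi_x}\Phi_y\rangle\le d_\pi^2\big(P^{R_1/n_1}+P^{1-R_1/n_1}\big)\le2d_\pi^2P^{R_1/n_1},$$

because $R_1\le n_1/2$ and $P\le1$. Insert this in (13). ∎

## References

1. G. 't Hooft, Nucl. Phys. B153 (1979) 141.
2. E. T. Tomboulis and L. G. Yaffe, Commun. Math. Phys. 100 (1985) 313.
3. C. Borgs and E. Seiler, Commun. Math. Phys. 91 (1983) 329.
4. T. Kanazawa, *Generalizing the Tomboulis-Yaffe inequality to SU(N) lattice gauge theories and general classical spin systems*, arXiv:0808.3442.
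5. G. Münster, Nucl. Phys. B180 (1981) 23.
6. T. G. Kovács and E. T. Tomboulis, Phys. Rev. Lett. 85 (2000) 704.
7. E. T. Tomboulis, arXiv:0707.2179; K. R. Ito and E. Seiler, arXiv:0803.3019; T. Kanazawa, arXiv:0805.2742.
8. OpenAI, *Exponential decay in two-dimensional classical O(n) models*, preprint (2026); J. Ding, F. Huang and P. Yang, arXiv:2611.04908.
9. S. Chatterjee, Commun. Math. Phys. 385 (2021) 1007.
10. R. L. Dobrushin and S. B. Shlosman, J. Stat. Phys. 46 (1987) 983.
11. OpenAI, 2026 preprints on the periodic spin-one Haldane gap and on mass bounds for the two-dimensional $O(4)$ model. Cited from memory for the idea only; no result from them is used.
12. C. N. Yang and T. D. Lee, Phys. Rev. 87 (1952) 404.
13. K. Osterwalder and E. Seiler, Ann. Phys. 110 (1978) 440.
14. B. Simon, Commun. Math. Phys. 77 (1980) 111.
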